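\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\pf}[1]{\noindent\textbf{Proof of #1.}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Self-similar transfer of energy for the wave kinetic equation.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The purpose of this paper is to determine how the energy of a weakly
turbulent system of Schr\"odinger waves is carried to high frequencies for
large times.

For the cubic Schr\"odinger equation in $\mathbb R^3$, and for spectra $f(t,x)$
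that depend only on the frequency $x=|k|^2$, the wave kinetic equation is
\begin{equation}\label{WKE}
\sqrt{x_1}\,\partial_t f_1=\frac12\iint W\,\big[(f_1+f_2)f_3f_4-(f_3+f_4)f_1f_2\big]\,dx_3\,dx_4 ,
\end{equation}
where $f_i=f(t,x_i)$, $x_1+x_2=x_3+x_4$ and $W=(\min_i x_i)_+^{1/2}$. If
$g=\sqrt x f$, the mass $M=\int g$ and the energy $E=\int xg$ are conserved.

Escobedo and Vel\'azquez proved in \cite{EV} that (\ref{WKE}) has global measure
valued solutions, and that $g(t)$ tends to $M\delta_0$ unless the initial datum
is carried by a lattice. The energy must then leave every bounded set of
frequencies. They conjectured that it does so in a self-similar way (see also
the introduction of \cite{KV1}). The reason is that, seen from large
frequencies, almost all the mass sits at the origin. Keeping only the
interactions in which this mass takes part, one is led to
\begin{equation}\label{QE}
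\partial_\tau G=Q(x^{-1/2}G),\qquad \tau=Mt,
\end{equation}
where
\begin{equation}\label{Q}
Q(n)(x)=\frac12\int_0^x n(y)n(x-y)\,dy+\int_0^\infty n(y)n(x+y)\,dy-2n(x)\int_0^xn(y)\,dy .
\end{equation}

Kierkels and Vel\'azquez constructed in \cite{KV1} solutions of (\ref{QE}) of the
form $\tau^{-1}\Phi(x/\sqrt\tau)$ with finite energy, and they obtained in
\cite{KV2} exponential bounds for their tails. To our knowledge, it has not been
proved that the profile $\Phi$ is unique, or that it attracts the solutions
of either (\ref{WKE}) or (\ref{QE}). The escape of the energy has been studied
for other four-wave equations in \cite{ST}. The stability results of
\cite{CDG}, \cite{EM} and \cite{W} concern Kolmogorov--Zakharov and
Rayleigh--Jeans spectra, whose energy is infinite.

We prove here that the profile is unique, and that the conjecture holds for
every weak solution of (\ref{WKE}) whose initial datum has finite mass and
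energy and is not a purely singular measure. This includes all the nonzero data
$g_0\ge0$ in $L^1((1+x)dx)$. No smallness or regularity is assumed.

There are two main difficulties. First, we know of no Lyapunov functional that
selects a profile among all the solutions of (\ref{QE}). The last term in
(\ref{Q}) is nonlocal and negative, and it prevents a general comparison principle.
Second, (\ref{QE}) does not approximate (\ref{WKE}) for $x$ of order one. That
region contains nearly all the mass, and solutions may blow up and condense
there.

Our strategy resembles the analysis of a linear coagulation equation in
\cite{EVc}. In that paper the operator is approximated, for large sizes, by a
singular and scale invariant one, and the sizes of order one are treated as a
boundary layer. Collisions with small particles act at infinity as a derivative
of order one half, which is handled by freezing the coefficients. The result is
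then reached by continuation in a parameter. Our proof has three analogous steps,
with $Q$ as the singular operator. Since our problem is nonlinear and far from
any explicit solution, we use, not the fundamental solution and the Sobolev
estimates of \cite{EVc}, but estimates from below.

These rest on the following remark. If $n=\bar n+w$, with $w\ge0$ and $w(x)=0$,
then
\[
Q(n)(x)-Q(\bar n)(x)\ge\int_0^x w(y)\big[\bar n(x+y)+\bar n(x-y)-2\bar n(x)\big]dy .
\]
Convex functions can therefore serve as lower barriers for arbitrary solutions.
We show that (\ref{QE}) preserves the convexity of $G$, and use this to place a
convex approximate solution of (\ref{QE}) below the given solution of
(\ref{WKE}). The boundary layer makes the barrier lose some energy each time
that its width doubles, but these losses are summable. Consequently every large
time limit $G$ lies above a nonzero convex solution $\bar G$ of (\ref{QE}).

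The functions $\bar G(\tau,x/\lambda)$, $\lambda\ge1$, are again solutions. The
continuation argument shows that if $G$ lies above one of them, then it also
lies above the one obtained by multiplying $\lambda$ by any factor up to $3/2$,
as long as the energy of the barrier does not exceed $E$. After finitely many
steps the two energies coincide, and so do the two solutions.

Several classical tools appear along the way. The reduction of large time
asymptotics to the uniqueness of source-type solutions is familiar from
nonlinear diffusion (cf.\ \cite{KaV}). So is the relation between order,
conservation and $L^1$ contraction (cf.\ \cite{CT}), which we combine with
Doeblin's minorization argument. We use a commutator estimate in the manner of
\cite{DL}. Barriers and spreading of positivity have been used for the Boltzmann
equation in \cite{GPV} and \cite{PW}.

The paper is organized as follows. Section 2 contains the definitions and the
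main results. In Section 3 we prove three auxiliary lemmas. They are used in
Section 4 to obtain a comparison principle for (\ref{WKE}). In Section 5 we
construct the barrier and justify the approximation of (\ref{WKE}) by
(\ref{QE}). Sections 6 and 7 contain the proofs of the two theorems.

\section{Weak solutions and main results.}

We write
\[
\Delta_y\varphi(x)=\varphi(x+y)+\varphi(x-y)-2\varphi(x).
\]
Let $\cG_\varphi$ be the symmetrization in $(x_1,x_2,x_3)$ of
\begin{equation}\label{unsym}
\frac{W}{2\sqrt{x_1x_2x_3}}\big[\varphi(x_3)+\varphi(x_4)-\varphi(x_1)-\varphi(x_2)\big],
\qquad x_4=x_1+x_2-x_3 .
\end{equation}
For $a\le b\le c$ it is given by
\begin{equation}\label{G}
6\,\cG_\varphi(a,b,c)=\frac{\Delta_{b-a}\varphi(c)}{\sqrt{bc}}
+\frac{\sqrt{(a+b-c)_+}}{\sqrt{abc}}\big[\varphi(c)+\varphi(a+b-c)-\varphi(a)-\varphi(b)\big].
\end{equation}
If $\varphi\in C^2([0,\infty))$, it extends continuously to $[0,\infty)^3$
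(cf.\ \cite[Lemma 2.5]{EV}). Let also $q_\varphi$ be the symmetric function equal
to $\Delta_y\varphi(x)/\sqrt{xy}$ for $0<y\le x$, and to $0$ for $y=0$. The
following notions of solution are those of \cite{EV} and \cite{KV1}. In
(\ref{WKE}), the condensate $g(\{0\})$ interacts with the rest of the spectrum.

\begin{defi}
Let $g(t)$, $t\ge0$, be a weakly continuous family of nonnegative measures on
$[0,\infty)$, whose total mass is locally bounded in time. It is a weak solution
of (\ref{WKE}) if
\begin{equation}\label{weak}
\frac d{dt}\int\varphi\,g=\iiint\cG_\varphi\;g\,g\,g
\end{equation}
for all $\varphi\in C^2_c([0,\infty))$. It is a weak solution of (\ref{QE}) if,
for the same functions $\varphi$,
\begin{equation}\label{weakQ}
\frac d{dt}\int\varphi\,g=\frac12\iint q_\varphi\;g\,g .
\end{equation}
\end{defi}

Global weak solutions are constructed in \cite{EV} and \cite{KV1}. We always
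assume that the initial energy is finite. We shall use three elementary
properties.

(P1) We have $|\cG_\varphi|+|q_\varphi|\le 3\|\varphi'\|_\infty$. By truncation,
$M$ and $E$ are conserved, and (\ref{weak}), (\ref{weakQ}) hold for all
$\varphi\in C^2$ with bounded derivative.

(P2) If $\varphi$ is convex, then $q_\varphi$ and both terms of (\ref{G}) are
nonnegative. Hence $\int\varphi\,g(t)$ is nondecreasing for every convex
Lipschitz function $\varphi$ (cf.\ \cite{EV}, \cite{Lu}).

(P3) Let $S_\lambda g$ be $\lambda$ times the image of $g$ under
$x\mapsto x/\lambda$, so that $S_\lambda g(x)=\lambda^2g(\lambda x)$ for
densities. If $g$ solves (\ref{WKE}), so do $S_\lambda g(\lambda^3t)$ and
$\mu g(\mu^2t)$, for $\lambda,\mu>0$. The first of these has mass $\lambda M$
and energy $E$. For (\ref{QE}) the corresponding solutions are
$S_\lambda g(\lambda^2t)$ and $\mu g(\mu t)$.

Our main results are the following.

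\begin{theo}\label{T1}
There exists a positive, decreasing and convex function $\Phi\in L^1(0,\infty)$,
with $\int_0^\infty y\Phi(y)\,dy=1$, that has the following property. Let $g$ be
any weak solution of (\ref{WKE}), with finite mass $M$ and energy $E$, such that
the absolutely continuous part of $g(0)$ is not zero. Then
\begin{equation}\label{main}
\lim_{t\to\infty}\int\psi\Big(\frac x{\sqrt{MEt}}\Big)\,x\,g(t,dx)
=E\int_0^\infty\psi(y)\,y\,\Phi(y)\,dy
\end{equation}
for every bounded continuous function $\psi$ on $(0,\infty)$. If moreover
$\int x^3g(0,dx)<\infty$, then for $1<s<3$,
\begin{equation}\label{moments}
\int x^s g(t,dx)\sim E\,(MEt)^{\frac{s-1}2}\int_0^\infty y^s\Phi(y)\,dy
\qquad\hbox{as }t\to\infty .
\end{equation}
\end{theo}

\begin{theo}\label{T2}
Let $g$ be a weak solution of (\ref{QE}) with finite energy $E$, such that the
absolutely continuous part of $g(0)$ is not zero. Then (\ref{main}) holds, with
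the same function $\Phi$ and with $M$ replaced by $1$.

In particular, let $\Psi\ge0$ belong to $L^1((1+x)dx)$, with $\int x\Psi=E>0$.
If $(t+t_0)^{-1}\Psi(x/\sqrt{t+t_0})$ is, for some $t_0>0$, the restriction to
$x>0$ of a weak solution of (\ref{QE}), then $\Psi(x)=\Phi(x/\sqrt E)$.
\end{theo}

\begin{rem}
Some hypothesis on $g(0)$ is needed in Theorem \ref{T1}, since every Dirac mass
is a stationary solution of (\ref{WKE}). We do not treat purely singular data,
and we do not obtain a rate of convergence.
\end{rem}

We close this Section with some conventions. If $\mu$ is a measure, $\mu(x)$ is
the density of its absolutely continuous part, and $m_s(\mu)=\int x^s\mu(dx)$.
Inequalities between densities hold almost everywhere. The letters $C$ and $c$
denote positive constants that may change from line to line.

\section{Small jumps and convexity. Some auxiliary results.}

The interactions with low frequencies produce a jump operator whose total rate
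may be infinite. Its coefficient $x^{-1/2}$ varies very little over a small
jump. The first lemma uses this fact to show that small jumps can be discarded
in estimates from below.

\begin{lem}\label{Lfreeze}
Let $\varrho>0$, let $g(t)$, $t_1\le t\le t_2$, be a weakly continuous family of
nonnegative Radon measures on $(0,\infty)$, and let $f=x^{-1/2}g$. Suppose that,
in the sense of distributions on $x>3\varrho$,
\begin{equation}\label{split}
\partial_tg=L_tf+r(t),\qquad L_tf=\int_{(0,\varrho)}\Delta_yf\;\kappa_t(dy).
\end{equation}
Here $\kappa_t\ge0$, the function $\varepsilon(t)=\int y\,\kappa_t(dy)$ is
bounded, and $r(t)$ is a bounded family of measures with $r\ge-Cf$.

Let $F$ be locally Lipschitz on $[t_1,t_2]\times(0,\infty)$ and let
$0\le\chi\in C^1_c((6\varrho,\infty))$. Let $\beta\in C^1(\mathbb R)$ be convex,
with $\beta=0$ on $(-\infty,0]$ and $\beta'\le1$. Then
\[
\Big[\int\sqrt x\,\chi\,\beta(F-f(x))\,dx\Big]_{t_1}^{t_2}
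\le\int_{t_1}^{t_2}\!\!\int\chi\,\beta'(F-f(x))\big(\sqrt x\,\partial_tF-r(x)\big)dx\,dt
+K\int_{t_1}^{t_2}\varepsilon\,dt ,
\]
where $K$ depends only on $\chi$ and $F$.
\end{lem}

\pf{Lemma \ref{Lfreeze}}
Let $\zeta_\delta$ be a standard mollifier, with $\delta<\varrho$. Define
$f_\delta=x^{-1/2}(g*\zeta_\delta)$, $z_\delta=F-f_\delta$ and
\[
e_\delta(x)=f*\zeta_\delta-f_\delta=\int\zeta_\delta(x-y)\big(1-\sqrt{y/x}\,\big)f(dy).
\]
On compact subsets of $(4\varrho,\infty)$ we have
$\|e_\delta\|_{L^1}\le C\delta$ and $\|e_\delta''\|_{L^1}\le C/\delta$. Therefore
\[
\int\chi\,|L_te_\delta|\,dx\le C\int\min\{\delta,y^2/\delta\}\,\kappa_t(dy).
\]
The last integrand is at most $y$, so this tends to zero in $L^1(t_1,t_2)$.
Since $\beta$ is convex, $\beta'(z_\delta)L_tz_\delta\le L_t\beta(z_\delta)$, and
(\ref{split}) gives
\[
\sqrt x\,\partial_t\beta(z_\delta)\le L_t\beta(z_\delta)
+\beta'(z_\delta)\big(\sqrt x\,\partial_tF-L_tF-L_te_\delta-r*\zeta_\delta\big).
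\]
We multiply by $\chi$ and integrate. The operator $L_t$ is symmetric,
$0\le\beta(z_\delta)\le F_+$, and $|L_t\chi|+\chi|L_tF|\le C\varepsilon(t)$. This
accounts for the term containing $K$. As $\delta\to0$, $f_\delta\to f(x)$ and
$r*\zeta_\delta\to r(x)$ almost everywhere. At the points where
$\beta'(z_\delta)\ne0$ we have $-r*\zeta_\delta\le Cf_\delta\le CF$. The result
then follows from Fatou's lemma and dominated convergence. \qed

The second lemma expresses that (\ref{QE}) preserves convexity.

\begin{lem}\label{Lconv}
Let $u(x)=\int(s-x)_+\,\mu(ds)$, where $\mu\ge0$ is a finite measure with compact
support in $[\eta,\infty)$, $\eta>0$. Let $U=u(0)$ and $n=x^{-1/2}u$. Then, in
the sense of distributions,
\begin{equation}\label{conv}
Q(n)''\ge-4U\mu\ \ \hbox{on }(0,\infty),\qquad
Q(n)''\le\frac{U^2}{x^2\sqrt{1-x/\eta}}\ \ \hbox{on }(0,\eta).
\end{equation}
\end{lem}

\pf{Lemma \ref{Lconv}}
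Let $n_s(x)=|x|^{-1/2}(s-|x|)_+$ and $N_s(x)=\int_0^xn_s$. Then
\[
Q(n)=\frac12\iint P_{r,s}\,\mu(dr)\mu(ds),\qquad P_{r,s}=n_r*n_s-2n_rN_s-2n_sN_r ,
\]
where the convolution is taken on $\mathbb R$. On $(0,\infty)$,
\[
n_s''=\sigma_s\one_{(0,s)}+s^{-1/2}\delta_s,\qquad
\sigma_s(z)=\tfrac34sz^{-5/2}+\tfrac14z^{-3/2},\qquad
\int_s^\infty\sigma_s=s^{-1/2}.
\]
The distribution $(n_r*n_s)''$ is locally integrable on $x>0$. Indeed, after a
partition of unity, both derivatives can be put on a factor that vanishes near
the origin. The singular part of $P_{r,s}''$ is therefore
$-2r^{-1/2}N_s(r)\delta_r-2s^{-1/2}N_r(s)\delta_s$. Its contribution to $Q(n)''$
is $-2x^{-1/2}(\int_0^xn)\,\mu\ge-4U\mu$. To obtain the first inequality it
remains to check that $P_{r,s}''\ge0$ for $x\ne r,s$. We may assume $r\le s$.

For $x>r$ we have $P_{r,s}(x)=\int_0^rn_r(y)\Delta_yn_s(x)\,dy$. If $x>s$ this is
convex, because $n_s$ is convex on $(0,\infty)$ and vanishes near $x$. If
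$r<x<s$, then
\[
P_{r,s}''(x)=\int n_r(z-x)\,n_s''(dz)-2N_r(r)\sigma_s(x)
\ge\int_0^rn_r(y)\Delta_y\sigma_s(x)\,dy\ge0 .
\]
Here we replaced the atom of $n_s''$ by $\sigma_s\one_{(s,\infty)}$, which has the
same mass. We then used that $n_r(z-x)$ is nonincreasing for $z\ge s$ and that
$\sigma_s$ is convex.

For $x<r$, the function $\int_0^xn_r(y)n_s(x-y)dy-2n_rN_s-2n_sN_r$ is a quadratic
polynomial with leading coefficient $\pi/8-8/3$. Hence
\begin{equation}\label{Psmall}
P_{r,s}''(x)=\frac\pi4-\frac{16}3+T_{r,s}+T_{s,r},\qquad
T_{r,s}=\int_{(x,s]}n_r(z-x)\,n_s''(dz).
\end{equation}
The substitution $\omega=\sqrt{1-x/z}$ gives
\begin{equation}\label{explicit}
\int_{(x,s]}\frac{n_s''(dz)}{\sqrt{z-x}}=\frac{s^{3/2}}{x^2\sqrt{s-x}}\ge\frac{3\sqrt3}{2x}.
\end{equation}
Since $n_r(z-x)\ge(x+r-s)_+(z-x)^{-1/2}$ for $x<z\le s$, and likewise with $r$
and $s$ exchanged,
\[
T_{r,s}+T_{s,r}\ge\frac{3\sqrt3}{2x}\big[(x+r-s)_++(x+s-r)_+\big]\ge3\sqrt3>\frac{16}3-\frac\pi4 .
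\]
This proves the first inequality in (\ref{conv}). For $x<\eta$, formulas
(\ref{Psmall}) and (\ref{explicit}) also give
$P''_{r,s}\le2rs\,x^{-2}(1-x/\eta)^{-1/2}$. The second inequality follows, since
$U=\int s\,\mu(ds)$. \qed

The last lemma fixes the length of the steps in the continuation argument.

\begin{lem}\label{Ldil}
Let $u\ge0$ be convex on $(0,\infty)$ and tend to zero at infinity. Let
$1\le\lambda\le3/2$ and $\bar n(x)=x^{-1/2}u(x/\lambda)$. Then
\[
2\bar n(y+d)-\bar n(2y+d)\le d^{-1/2}u(d)\qquad\hbox{for }0<d\le y .
\]
\end{lem}

\pf{Lemma \ref{Ldil}}
By linearity and scaling we may take $u=(s-x)_+$ and $d=1$. With $z=y+1\ge2$, we
must show that
\[
(s-1)_+-2z^{-1/2}\Big(s-\frac z\lambda\Big)_++(2z-1)^{-1/2}\Big(s-\frac{2z-1}\lambda\Big)_+\ge0 .
\]
This function of $s$ is piecewise affine, and it is nonnegative for
$s\le z/\lambda$. At $s=(2z-1)/\lambda$ it equals
\[
\lambda^{-1}\big[(z-1)(2-2z^{-1/2})+1-\lambda\big]\ge\lambda^{-1}(3-\sqrt2-\lambda)>0 .
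\]
Its slope beyond that point is $1-2z^{-1/2}+(2z-1)^{-1/2}$, which is nonnegative
because $x^{-1/2}$ is convex. \qed

\section{Lower estimates for the cubic equation.}

In this Section $g$ is a nonzero weak solution of (\ref{WKE}) and $f=x^{-1/2}g$.
The condensate is included in the integrals with respect to $f$ by reading
$W f(da)$ as $(W/\sqrt a)\,g(da)$ and letting $a\to0$. The mass that is seen
from the frequency $x$ is
\[
\cM(t,x)=\int\sqrt{a\wedge x}\;f(t,da)=\int\min\{1,\sqrt{x/a}\}\,g(t,da).
\]
The last weight is nonincreasing in $a$, and it lies above the convex function
$a\mapsto\sqrt{x/(x+a)}$. Jensen's inequality and Chebyshev's correlation
inequality give
\begin{equation}\label{cM}
M\sqrt{\frac x{x+E/M}}\le\cM\le M,\qquad \int a\sqrt{a\wedge x}\;f(da)\le\frac EM\,\cM .
\end{equation}

In double integrals over pairs of frequencies, we denote by $a$ the smaller
one, by $b$ the larger one, and we put $d=b-a$. We define
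\[
W_+=\sqrt{a\wedge x},\qquad W_-=\sqrt{a\wedge(x-d)_+},\qquad
W_0=\sqrt{a\wedge x\wedge(a+b-x)_+},
\]
and $k=W_++W_--W_0$. Since $W_0=W_+$ for $x<b$, and $W_-=W_+$ for $x\ge b$,
\begin{equation}\label{k}
0\le k\le2W_-\le W_++W_-\le2\sqrt{a\wedge x}.
\end{equation}

For $\varrho>0$, restrict the measure $\frac12Wf(dx_1)f(dx_2)f(dx_3)$ to the
triples with at most one entry below $\varrho$, and let $\Gamma^\varrho$ be its
image under the map $x_1+x_2-x_3$. We use (\ref{unsym}) for these triples and
(\ref{G}) for the others. This shows that (\ref{split}) holds with
\begin{equation}\label{r}
r=\Gamma^\varrho-\Big(\frac12\iint_{b\ge\varrho}k\,ff\Big)f ,
\end{equation}
where $\kappa_t$ is the image of $\frac12b^{-1/2}\one_{a<b<\varrho}\,gg$ under $d$.
In particular $\varepsilon(t)\le M^2\sqrt\varrho$ and
$r\ge-2M^2\varrho^{-1/2}f$.

We say that a Lipschitz function $F(t,x)$ on $[t_1,t_2]\times[0,\infty)$ is
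$\Lambda$-admissible, with $\Lambda\ge1$, if $0\le F\le\Lambda$,
$|\partial_xF|\le\Lambda$ and $F=0$ for $x\ge\Lambda$.

\begin{lem}\label{Lmaster}
Let $F$ be $\Lambda$-admissible and $v=(F-f(x))_+$. Let $y_0>0$, and let
$\theta(t)\ge0$ be Lipschitz. Then
\begin{multline}\label{master}
\Big[\int\sqrt x\,(v-\theta)_+dx\Big]_{t_1}^{t_2}\\
\le\int_{t_1}^{t_2}\!\!\int_{\{v>\theta\}}\Big(\sqrt x\,(\partial_tF-\theta')
+2M\sqrt{y_0}\,\|\partial_xF\|_\infty\cM-S\Big)dx\,dt
\end{multline}
holds with
\[
S=S_1:=\Gamma^{y_0}(x)-2\big(My_0^{-1/2}+\Lambda^2\big)\cM F .
\]
If $F$ is convex in $x$ and $E\le M$, it also holds with
\[
S=S_2:=\cM\Big(Q(F)-C_0\Lambda^6\,\frac{E+1}M-C_0\Lambda\|v\|_{L^1}\Big)
-\frac{3M^2}{y_0}\sqrt x\,\|v\|_{L^\infty},
\]
where $C_0$ is an absolute constant and the norms of $v$ are taken in $x$.
\end{lem}

\pf{Lemma \ref{Lmaster}}
Let $\ell=F-v=\min\{f(x),F\}$. Then $p=f-\ell$ is a nonnegative measure, and it
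contains the condensate. Take $\varrho<y_0$ and expand $f=p+\ell$ in (\ref{r}).

The terms of $\Gamma^\varrho$ that have a factor $\ell$ are absolutely
continuous. In these terms we relax the constraint, and only ask that at most
one of the frequencies carried by $p$ be below $\varrho$. If a triple added in
this way contributes to $x>3\varrho$, it has two entries below $\varrho$, one of
them carried by $\ell$, and one entry above $\varrho$. The error is thus a
function $\epsilon_\varrho$ with
$\|\epsilon_\varrho\|_{L^1}\le C\Lambda\varrho\cdot M\cdot M\varrho^{-1/2}$.

On the set $\{v>0\}$ we have $f(x)=\ell(x)$. There the terms that are quadratic
in $p$ add up to $\frac12\iint_{b\ge\varrho}\mathcal T\ell\;pp$, where
\begin{equation}\label{T}
\mathcal T\ell=W_+\ell(x+d)+W_-\ell(x-d)+W_0\ell(a+b-x)-k\,\ell(x).
\end{equation}
By (\ref{k}), $\mathcal T\ell\ge W_-\Delta_d\ell$. Also
$\mathcal T\ell\ge\mathcal D\ell$, where
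\[
\mathcal D\ell=W_+\big(\ell(x+d)-\ell(x)\big)+W_-\big(\ell(x-d)-\ell(x)\big).
\]
We claim that, for both choices of $S$,
\begin{equation}\label{claim}
r(x)\ge\frac12\iint_{\varrho\le b<y_0}\mathcal D\ell\;pp+S-\epsilon_\varrho
\qquad\hbox{on }\{v>0,\ x>3\varrho\}.
\end{equation}

Consider first $S_1$. The gain terms in the integral in (\ref{claim}) come from
triples with two entries below $y_0$, so they are not counted in
$\Gamma^{y_0}$. In the remaining loss terms, either $b\ge y_0$ or one of the two
factors is $\ell$. By (\ref{k}) they are bounded by $2My_0^{-1/2}\cM F$ and
$2\Lambda^2\cM F$ respectively.

Consider now $S_2$. By convexity,
$\mathcal T\ell\ge W_-\Delta_d\ell\ge-2W_-\|v\|_{L^\infty}$. If $b\ge y_0$ and
$W_-\neq0$, then $x+a>y_0$, and so $W_-\le\sqrt{2ax/y_0}$. The pairs with
$b\ge y_0$ therefore give the last term of $S_2$. The terms that are linear in
$p$ are bounded below by $\int K_\ell(x,a)\,p(da)$, where $a\ge0$ is now arbitrary
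and
\[
K_\ell(x,a)=\int W\ell(y)\ell(y+x-a)\,dy+\frac12\int W\ell(y)\ell(x+a-y)\,dy
-\ell(x)\int k\,\ell(y)\,dy .
\]
Here $k$ is evaluated at the pair $\{a,y\}$. Since $k\ge0$ and $\ell\le F$, we
have $K_\ell\ge K_F-3\Lambda\sqrt{a\wedge x}\,\|v\|_{L^1}$. In $K_F$ we restrict
the first integral to $y\ge2a$ and the second one to $a\le y\le x$. In these
regions $W=\sqrt{a\wedge x}$. In the third integral $k\le2\sqrt{a\wedge x}$, and
$k=0$ for $y>x+a$. Since $F$ is $\Lambda$-admissible, we obtain
\begin{equation}\label{diff}
K_F(x,a)\ge\sqrt{a\wedge x}\,\big(Q(F)(x)-C\Lambda^3a\big)\qquad\hbox{for all }a,x>0.
\end{equation}
By (\ref{cM}),
\[
\int K_\ell(x,a)\,f(da)\ge\cM\big(Q(F)-C\Lambda^3E/M-3\Lambda\|v\|_{L^1}\big).
\]
Finally, $\int K_\ell\,\ell\,da$ and the terms without any factor $p$ are bounded
in absolute value by $C\Lambda^6\sqrt{x\wedge1}\le C\Lambda^6\cM/M$. This proves
(\ref{claim}).

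We now apply Lemma \ref{Lfreeze} to $F-\theta$, and use (\ref{claim}). Notice
that $\beta(F-\theta-f(x))=\beta(v-\theta)$, and that
\[
-\beta'(v-\theta)\,\mathcal D\ell\le\mathcal D\beta(v-\theta)+\beta'(v-\theta)|\mathcal DF| .
\]
Since $|\mathcal DF|\le2b\sqrt{a\wedge x}\,\|\partial_xF\|_\infty$, the last term
produces the second term on the right of (\ref{master}). The operator
$\mathcal D$ is symmetric in $L^2(0,\infty)$, because $W_-(x+d)=W_+(x)$. Let
$\chi$ vanish on $(0,\delta)$, increase on $(\delta,2\delta)$, and be equal to
one on $[2\delta,\Lambda+y_0]$. Then
\[
\int\chi\,\mathcal D\beta(v-\theta)\,dx\le\Lambda\int_0^\Lambda|\mathcal D\chi|\,dx
\le2\Lambda\sqrt a\,\min\{d,2\delta\}\le C\Lambda\sqrt{ab\,\delta}.
\]
The integral of this against $pp$ is at most $C\Lambda M^2\sqrt\delta$. We obtain
(\ref{master}) by letting first $\varrho\to0$, then $\delta\to0$, and finally
$\beta(z)\to z_+$. \qed

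\begin{lem}\label{Lpos}
Suppose that the absolutely continuous part of $g(0)$ is not zero. For every
$R>0$ there exist $t_0>0$ and $c>0$ such that $f(t_0,x)\ge c$ on $(0,R)$.
\end{lem}

\pf{Lemma \ref{Lpos}}
Let $\phi\ge0$ be Lipschitz with bounded support. We first observe that
\begin{equation}\label{spread}
\begin{array}{l}
\hbox{if }\Gamma^{y_0}(x)\ge c\,\cM\hbox{ on }(t_1,t_0)\times\{\phi>0\},\\[2pt]
\hbox{then }f\ge\epsilon(t-t_1)\phi\hbox{ on }[t_1,t_0]\hbox{ for some }\epsilon>0 .
\end{array}
\end{equation}
Indeed, take $F=\epsilon(t-t_1)\phi$, $\theta=0$ and $S=S_1$ in (\ref{master}). By
(\ref{cM}), $\sqrt x\le C\cM$ on bounded sets. The integrand on the right is then
at most $(C\epsilon-c)\cM$, and $v=0$ if $\epsilon$ is small.

Choose $c_1>0$ such that $\{f(0,x)\ge2c_1\}$ has positive measure. Let $I$ be a
short interval centred at a positive density point of this set, and let $I'$ be
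its middle half. We apply (\ref{master}), with $S=S_1$, to a time independent
function $F\le2c_1$ that is supported in $I$ and equal to $2c_1$ on $I'$. This
gives $\int\sqrt x\,v(t)\le\int\sqrt x\,v(0)+Ct$. If $I$ and then $t_0$ are small
enough, it follows that
\[
|\{x\in I':f(t,x)<c_1\}|\le|I'|/100\qquad\hbox{for }0\le t\le t_0 .
\]
Let $I''$ be the middle third of $I'$ and let $x\in I''$. For at least half of
the pairs $(x_1,x_2)\in I''\times I''$, we have $f\ge c_1$ at the three points
$x_1$, $x_2$ and $x_1+x_2-x$. Hence $\Gamma^{y_0}\ge c$ on $I''$ for small $y_0$.
By (\ref{spread}), $f$ is bounded below on some interval $[x_-,x_+]$ for
$t_0/2\le t\le t_0$.

Such a bound implies that, on every compact subset of
$(2x_--x_+,2x_+-x_-)\cap(0,\infty)$, we have $\Gamma^{y_0}\ge c$ for small $y_0$.
We may assume $R\ge2E/M$. After finitely many applications of (\ref{spread}), we
get $f\ge c$ on $[t_1,t_0]\times[R,4R]$ for some $t_1<t_0$. For $x\le R$, the
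triples with $x_1\le R$ and $2R\le x_3\le3R$ then give
\[
\Gamma^{R}(x)\ge c\int_{[0,R]}\min\{1,\sqrt{x/a}\}\,g(da)\ge\frac c2\,\cM ,
\]
because $g([0,R])\ge M/2$ and the weight is nonincreasing. One more application
of (\ref{spread}) gives the bound on $(0,R/2)$, and $R$ is arbitrarily large.
\qed

We can now prove the comparison principle.

\begin{prop}\label{Pcomp}
Suppose that $E\le M$. Let $F$ be $\Lambda$-admissible on $[t_1,t_2]$ and convex
in $x$. Assume that, for some $\gamma>0$,
\begin{equation}\label{sub}
\sqrt x\,\partial_tF\le\cM\Big(Q(F)-C_0\Lambda^6\,\frac{E+1}M-\gamma\Big)
\qquad\hbox{a.e. on }\{F>0\}.
\end{equation}
If $f(t_1)\ge F(t_1)$, then $f(t)\ge F(t)$ for all $t\in[t_1,t_2]$.
\end{prop}

\pf{Proposition \ref{Pcomp}}
By weak continuity, the set of times at which $f\ge F$ is closed. It is therefore
enough to prove the inequality on a short interval $[t_1,t_1']$. Fix $y_0$ such
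that $2M\Lambda\sqrt{y_0}\le\gamma/2$, and take $S=S_2$. The integrand on the right
of (\ref{master}) is then at most
\[
\cM\big(C_0\Lambda\|v\|_{L^1}-\gamma/2\big)+\sqrt x\,\big(3M^2y_0^{-1}\|v\|_{L^\infty}-\theta'\big).
\]
The choice $\theta=0$ gives $\int\sqrt x\,v\le C(t-t_1)$. Since $v\le\Lambda$,
it follows that $C_0\Lambda\|v\|_{L^1}\le\gamma/2$ on some interval $[t_1,t_1']$.
On that interval we choose
$\theta(t)=3M^2y_0^{-1}\int_{t_1}^t\|v\|_{L^\infty}$, and obtain
$\|v(t)\|_{L^\infty}\le\theta(t)$. By Gronwall's lemma, $v=0$. \qed

\section{Approximating the cubic operator by $Q$.}

We first construct the barrier over a time interval in which its width doubles.
Let $\cK_\eta$ be the set of functions $\int(s-x)_+\,\mu(ds)$, where $\mu\ge0$ is a
finite measure on $[\eta,1/\eta]$.

\begin{lem}\label{Lstage}
There exist $N\ge5$, $C_1>0$ and $\eta_*>0$ with the following property. Let
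$\eta\le\eta_*$ and $\xi=\eta^N$. Let $u_*\in\cK_\eta$ satisfy
\begin{equation}\label{start}
3/4\le m_1(u_*)\le1,\qquad m_{1/2}(u_*)\le3,\qquad m_3(u_*)\le3 .
\end{equation}
Then there are functions $u(\tau)\in\cK_\eta$, $1\le\tau\le4$, with $u(1)=u_*$,
such that:

(i) $m_{1/2}(u(\tau))\le3\tau^{-1/4}$ and $m_3(u(\tau))\le3\tau$.

(ii) For a step function $\sigma\mapsto\sigma'$ with $0\le\sigma-\sigma'\le\xi$,
\[
u(\tau)=u_*+\int_1^\tau Q\big(x^{-1/2}u(\sigma')\big)d\sigma-\rho(\tau),
\qquad\rho\ge0,\quad m_1(\rho)\le C_1\sqrt\eta .
\]

(iii) The function $F(\tau,x)=(x+\xi)^{-1/2}u(\tau,x+\xi)$ is convex in $x$ and
$\xi^{-2}$-admissible. Almost everywhere on $\{F>0\}$,
\begin{equation}\label{subF}
\sqrt x\,\partial_\tau F\le\vartheta\,\big(Q(F)-\eta^5\big)
\qquad\hbox{for all }\vartheta\in\Big[\sqrt{\tfrac x{x+\xi}},\,1\Big].
\end{equation}
\end{lem}

\pf{Lemma \ref{Lstage}}
In this proof the constants $C$ do not depend on $N$ or $\eta$. We choose first
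$N$ large and then $\eta_*$ small.

Let $u\in\cK_\eta$ with $1/2\le m_1(u)\le1$, and put $U=u(0)$, $n=x^{-1/2}u$. The
moments $m_1$ and $m_3$ of $(s-x)_+$ are $s^3/6$ and $s^5/20$. Thus
\begin{equation}\label{U}
3\eta^2\le U\le6\eta^{-2},\qquad U(1-x/\eta)\le u\le U,\qquad|u'|\le U/\eta .
\end{equation}
We have $\int\varphi\,Q(n)=\iint_{y<x}n(x)n(y)\Delta_y\varphi(x)\,dx\,dy$. Using
$\Delta_yx^3=6xy^2$, $\Delta_y\sqrt x\le-y^2x^{-3/2}/4$ and the monotonicity of
$u$, we obtain
\begin{equation}\label{mom}
m_1(Q(n))=0,\qquad m_3(Q(n))\le3,\qquad m_{1/2}(Q(n))\le-\frac D{10},
\end{equation}
where $D=\int\sqrt x\,u^2dx$. By (\ref{U}), $D\ge U^2\eta^{3/2}/17$. Moreover
$m_{1/2}(u)\le D^{1/2}R^{3/4}+R^{-1/2}$ for all $R>0$, whence
$D\ge m_{1/2}(u)^5/32$.

Since $Q(n)$ has bounded support, $Q(n)=\int(s-x)_+\,Q(n)''(ds)$. We split this
integral as $Q_-+Q_0+Q_+$, according to whether $s<\eta$, $\eta\le s\le1/\eta$ or
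$s>1/\eta$. By Lemma \ref{Lconv}, $Q_\pm\ge0$, $Q_0+4Uu\in\cK_\eta$ and
\begin{equation}\label{losses}
m_1(Q_-)\le U^2\eta^2\le17\sqrt\eta\,D,\qquad m_1(Q_+)\le4\eta^2\,m_3(Q_+).
\end{equation}
The maximum of a function in $\cK_\eta$ is at most twice its value at $\eta/2$.
Also $Q_0(\eta/2)\le Q(n)(\eta/2)\le CU^2|\log\eta|$. Hence
\begin{equation}\label{Q0}
|Q_0|+\eta\,|Q_0'|\le C_2U^2|\log\eta|
\end{equation}
for an absolute constant $C_2$.

\emph{Construction of $u(\tau)$.} We divide $[1,4]$ into intervals
$[\tau_i,\tau_{i+1}]$ of length at most $\xi$. On each of them we define
\begin{equation}\label{scheme}
u(\tau)=\Big(u(\tau_i)+(\tau-\tau_i)(Q_0-\eta^3)\Big)_+ ,
\end{equation}
where $Q_0$ is computed from $u(\tau_i)$. Suppose that at the times
$\tau_0,\dots,\tau_i$ the function $u$ belongs to $\cK_\eta$ and
$1/2\le m_1(u)\le1$. Since $4U\xi\le1$, the function
$u(\tau_i)+(\tau-\tau_i)Q_0$ belongs to $\cK_\eta$. The identity in (ii) then holds
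up to $\tau_{i+1}$. The function $\rho\ge0$ collects the terms $Q_\pm$ and the
effect of the constant $\eta^3$.

By (\ref{mom}), $m_3(u(\tau))+m_3(\rho(\tau))\le3\tau$. Writing
$\mathsf m(\tau)=m_{1/2}(u(\tau))$, we also have on each interval
\[
\mathsf m(\tau)\le\mathsf m(\tau_i)-(\tau-\tau_i)\frac{D}{10}
\le\mathsf m(\tau_i)-(\tau-\tau_i)\frac{\mathsf m(\tau_i)^5}{320}.
\]
It follows that $\int_1^\tau D(\sigma')\,d\sigma\le30$ and, by the convexity of
$z^{-4}$, that $\mathsf m(\tau)^{-4}\ge1/81+(\tau-1)/80$. This gives (i). By
(\ref{losses}),
\[
m_1(\rho)\le510\sqrt\eta+48\eta^2+2\eta\le C_1\sqrt\eta .
\]
In particular $1/2\le m_1(u(\tau))\le1$. The function (\ref{scheme}) belongs to
$\cK_\eta$ unless it is supported in $[0,\eta]$. In that case we would have
$m_1\le\sqrt\eta\,m_{1/2}\le3\sqrt\eta$, which is false. By induction, (i) and (ii)
hold on $[1,4]$.

\emph{Proof of (iii).} The convexity of $F$ is clear, and its admissibility
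follows from (\ref{U}). Fix $\tau\in(\tau_i,\tau_{i+1})$, let $U$, $n$ and $Q_0$
refer to $u(\tau_i)$, and put $X=x+\xi$. On $\{F>0\}$,
\[
\sqrt x\,\partial_\tau F=\sqrt{x/X}\;\big(Q_0(X)-\eta^3\big).
\]
Notice also that $|u(\tau)-u(\tau_i)|\le\eta^{-C}\xi\le U/4$.

Suppose first that $x\ge\sqrt\xi$. By (\ref{U}),
\begin{align*}
\|F-n\|_{L^1}&\le\eta^{-C}\xi^{1/2},&\sup_{y\ge x/2}|F-n|&\le\eta^{-C}\xi^{1/4},\\
\|F+n\|_{L^1}&\le\eta^{-C},&\sup_{y\ge x/2}(F+n)&\le\eta^{-C}\xi^{-1/4}.
\end{align*}
In each term of (\ref{Q}), one factor is evaluated at a point not smaller than
$x/2$. Hence $|Q(F)-Q(n)|(x)\le\eta^{-C}\xi^{1/4}$. By (\ref{Q0}),
$Q_0(X)\le Q(n)(x)+\eta^{-C}\xi$. Both $\sqrt{x/X}$ and $\vartheta$ lie in
$[1-\sqrt\xi,1]$. Therefore
\[
\sqrt x\,\partial_\tau F\le\vartheta\big(Q(F)-\eta^3+\eta^{-C}\xi^{1/4}\big),
\]
and (\ref{subF}) follows if $N$ is large.

Suppose now that $x<\sqrt\xi$. We have $u(\tau)\le2U$, and $u(\tau)\ge U/4$ on
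$[0,\eta/2]$. Since $F$ is nonincreasing,
\[
Q(F)(x)\ge\int_x^\infty F^2-2F(x)\int_0^xF
\ge\frac{U^2}{16}\log\frac\eta{4\sqrt\xi}-16U^2 .
\]
For large $N$ this exceeds $C_2U^2|\log\eta|+U^2$. On the other hand
$U^2\ge\eta^5$, and $\sqrt x\,\partial_\tau F\le\vartheta\,C_2U^2|\log\eta|$ by
(\ref{Q0}). This proves (\ref{subF}). \qed

We next define the class that contains the large time limits. Let $\mathcal A$ be
the set of $\varphi\in C^2([0,\infty))$ such that $\varphi(0)=0$ and $\varphi''$
has compact support in $(0,\infty)$. For $\varphi\in\mathcal A$ and $y\le x$, there
is $\delta>0$ such that
\begin{equation}\label{qbound}
|q_\varphi(x,y)|\le\|\varphi''\|_\infty\,y^{3/2}x^{-1/2}\,\one_{x>\delta}.
\end{equation}
The functions $\varphi(x)/x$ and $q_\varphi(x,y)/(xy)$ are thus bounded and
continuous. Both sides of (\ref{weakQ}) therefore pass to the limit when the
measures $xg$ converge narrowly on $(0,\infty)$.

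\begin{defi}
A family $G(\tau)$, $\tau>0$, of nonnegative measures on $(0,\infty)$ is a source
solution with energy $E>0$ if $m_1(G(\tau))=E$ for all $\tau$, if the integrated
form of (\ref{weakQ}) holds for all $\varphi\in\mathcal A$, and if for some
constant $C$
\begin{equation}\label{source}
m_{1/2}(G(\tau))\le C\tau^{-1/4},\qquad
\int_{x>R}x\,G(\tau,dx)\le\frac{C\tau}{R^2}\qquad\hbox{for all }\tau,R>0 .
\end{equation}
It is called convex if each $G(\tau)$ has a convex density.
\end{defi}

Let $g$ be as in Theorem \ref{T1}. Put $N'=12N+6$ and $\eta_j=2^{-j/N'}\eta_0$. We
fix $\eta_0<\min\{\eta_*,1/C_0\}$ so small that
$(C_1+3)\sum_j\sqrt{\eta_j}\le1/4$.

The conclusions of Theorem \ref{T1} are invariant under translations in time and
under the scalings (P3). We first apply $S_\lambda$, in order to have
$E/M\le\eta_0^{N'}/2$. We then move the origin of time to the time $t_0$ of Lemma
\ref{Lpos}, with $R=1$. Finally we multiply $g$ by a large constant. We may thus
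assume that
\begin{equation}\label{normal}
\frac{E+1}M\le\eta_0^{N'},\qquad f(0,x)\ge6\,\eta_0^{-N/2}\ \ \hbox{on }(0,1).
\end{equation}
For $\lambda\ge1$ and $\tau\ge\lambda^{-2}$ we define
\[
g^\lambda(\tau)=S_\lambda\,g\Big(\frac{\lambda^2\tau-1}M\Big).
\]
This is a solution of (\ref{WKE}) in the time variable $\tau/(\lambda M)$, with
mass $\lambda M$ and energy $E$.

\begin{prop}\label{Plimit}
Every sequence $\lambda\to\infty$ has a subsequence along which
$xg^\lambda(\tau)\to xG(\tau)$ narrowly on $(0,\infty)$ for all $\tau>0$. The limit
$G$ is a source solution with energy $E$. Moreover, there is a convex source
solution $\bar G$ such that $G\ge\bar G$.
\end{prop}

\pf{Proposition \ref{Plimit}}
\emph{The equation.} Let $\varphi\in\mathcal A$ be linear on $[0,2\delta]$, and let
$a\le b\le c$. We have $|\Delta_{b-a}\varphi(c)-\Delta_b\varphi(c)|\le Cab$. When
$c<a+b$, the bracket in (\ref{G}) is bounded by $C(c-a)(c-b)\le Cab$. Together
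with (\ref{qbound}), this gives
\[
\big|6\cG_\varphi(a,b,c)-q_\varphi(a,b)-q_\varphi(a,c)-q_\varphi(b,c)\big|
\le C(ab)^{3/4}\,\one_{c>\delta}.
\]
Since $m_{3/4}(g^\lambda)\le(\lambda M)^{1/4}E^{3/4}$ and
$g^\lambda((\delta,\infty))\le E/\delta$, we deduce that
\begin{equation}\label{approx}
\frac d{d\tau}\int\varphi\,g^\lambda=\frac12\iint q_\varphi\,g^\lambda g^\lambda+O(\lambda^{-1/2}).
\end{equation}

\emph{Large frequencies.} Take $\varphi=R\psi(x/R)$, where $\psi\in\mathcal A$ is
convex, $\psi=0$ on $[0,1]$ and $\psi'=1$ on $[2,\infty)$. Then
$q_\varphi\le Cxy/R^2$ and $\int\varphi\,g^\lambda(\lambda^{-2})\to0$. By
(\ref{approx}),
\begin{equation}\label{tight1}
\limsup_{\lambda\to\infty}\int_{x>4R}x\,g^\lambda(\tau,dx)\le CE^2\tau R^{-2}.
\end{equation}

\emph{Small frequencies.} We first show that $\int\min\{x,R\}\,g(t)\to0$ for every
$R$. This is contained in \cite[Theorem 3.2]{EV}, but the proof is short in our
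setting. Let $\varphi=e^{-x}$. By (P2), $\iiint\cG_\varphi\,ggg$ is nonnegative and
integrable in time. Along some sequence $t\to\infty$, the measures $g(t)$ thus
converge narrowly to a measure for which this integral vanishes. Since
$\cG_\varphi(x,y,y)>0$ for $x<y$, the limit is of the form $M\delta_{a}$. For every
$R>0$, the integral $\int(R-x)_+\,g(t)$ is nondecreasing, and it is positive by
(\ref{normal}). Hence $a=0$. The assertion follows, because $\int\min\{x,R\}\,g(t)$
is nonincreasing.

Next, take $\varphi=Rx/(R+x)$ with $R\ge R_\lambda:=4E/(\lambda M)$. Then
$\cG_\varphi\le0$ everywhere, and $\cG_\varphi\le-1/C$ when $a\le R/2$ and
$b,c\in[R,2R]$. Since $g^\lambda([0,R/2])\ge\lambda M/2$ and $0\le\varphi\le x$,
\[
\int_{\lambda^{-2}}^\infty g^\lambda(\tau,[R,2R])^2\,d\tau\le CE .
\]
Finally, let $\varphi_\epsilon=\min\{x/\sqrt\epsilon,\sqrt x\}$. By (P2),
$\int\varphi_\epsilon\,g^\lambda(\tau)$ is at most its average over
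$[\tau/2,\tau]$. By the previous paragraph, the contribution of
$[0,2R_\lambda]$ to this average tends to zero. Summing over dyadic values of $R$,
\begin{equation}\label{tight2}
\limsup_{\lambda\to\infty}\int\varphi_\epsilon\,g^\lambda(\tau)
\le C\sum_R\sqrt R\,\min\Big\{\sqrt{\frac E\tau},\frac ER\Big\}\le CE^{3/4}\tau^{-1/4},
\end{equation}
uniformly in $\epsilon$.

By (\ref{tight1}) and (\ref{tight2}), the measures $xg^\lambda(\tau)$ are tight in
$(0,\infty)$. By (\ref{approx}) they are weakly equicontinuous in $\tau$. A
subsequence therefore converges for all $\tau$, and the limit is a source solution
with energy $E$.

\emph{The lower bound.} We define $u_j(\tau)$, for $1\le\tau\le4$ and $j\ge0$, by
Lemma \ref{Lstage} with $\eta=\eta_j$. We start from $u_0(1)=6(1-x)_+$. To define
$u_{j+1}(1)$, we write $S_2u_j(4)=\int(s-x)_+\,\mu(ds)$ and discard the part
$s<\eta_{j+1}$. By (i), the moments $m_{1/2}$ and $m_3$ of $S_2u_j(4)$ are at most
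$3$. The discarded energy is thus at most $3\sqrt{\eta_j}$. By the choice of
$\eta_0$, condition (\ref{start}) holds at every stage, and $m_1(u_j(\tau))$ tends
to some $\bar E\ge3/4$ as $j\to\infty$.

Let $F_j$ be the function associated with $u_j$ in (iii). We claim that
\begin{equation}\label{barrier}
x^{-1/2}g^{2^j}(\tau)\ge F_j(\tau)\qquad\hbox{for }1\le\tau\le4,\ j\ge0 .
\end{equation}
For $j=0$ and $\tau=1$ this follows from (\ref{normal}). With
$\Lambda=\eta_j^{-2N}$ we have
\[
C_0\Lambda^6\,\frac{E+1}{2^jM}\le C_0\,\eta_j^{N'-12N}<\eta_j^5 .
\]
By (\ref{cM}), applied to $g^{2^j}$, we may take $\vartheta=\cM/(2^jM)$ in
(\ref{subF}). This gives (\ref{sub}), and Proposition \ref{Pcomp} propagates
(\ref{barrier}) from $\tau=1$ to $\tau=4$. Now $g^{2^{j+1}}(1)=S_2g^{2^j}(4)$, and
$S_2$ turns the shift $\eta_j^N$ into $\eta_j^N/2\le\eta_{j+1}^N$. Since the barriers
are nonincreasing in $x$, (\ref{barrier}) holds for $j+1$ and $\tau=1$. The claim
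follows by induction.

Let $u(\tau)=S_{2^{-j}}u_j(4^{-j}\tau)$ for $4^j\le\tau<4^{j+1}$, and let
$u^\lambda(\tau)=S_\lambda u(\lambda^2\tau)$. These functions are convex and satisfy
the bounds (i). By (ii), they satisfy the integrated form of (\ref{weakQ}) for
$\varphi\in\mathcal A$, up to a time lag and a remainder. Both tend to zero as
$\lambda\to\infty$, locally uniformly in $\tau>0$. As above, a further subsequence
converges to a source solution $\bar G$, which is convex and has energy $\bar E$.
The shifts in (\ref{barrier}) tend to zero, and therefore $G\ge\bar G$. \qed

\section{Proof of Theorem \ref{T1}.}

It remains to identify the limit. We need two lemmas on source solutions.

\begin{lem}\label{Lsource}
Let $G$ be a source solution.

(i) The function $m_0(G(\tau))$ belongs to $L^2_{loc}(0,\infty)$.

(ii) If $G$ is convex, then it is locally Lipschitz in $(\tau,x)$ and solves
(\ref{QE}) almost everywhere. For every $R>0$ there is $c_R>0$ such that
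$G(\tau,R\sqrt\tau)\ge c_R/\tau$ for all $\tau>0$.
\end{lem}

\pf{Lemma \ref{Lsource}}
Take a concave $\varphi\in\mathcal A$ with $\varphi''=-1/R$ on $[R,4R]$ and
$0\le\varphi\le C\sqrt{Rx}$. Then $q_\varphi\le-1/4$ on $[R,2R]^2$, and so
\[
\int_{\tau_1}^\infty G(\tau,[R,2R])^2\,d\tau\le C\sqrt R\;m_{1/2}(G(\tau_1)).
\]
We obtain (i) by summing the square roots over dyadic $R\le1$.

Let $G$ be convex and $n=x^{-1/2}G$. Then $G$ is nonincreasing and
$G\le2E/x^2$. The function $Q(n)$ is understood as
\[
Q(n)(x)=\int_0^{x/2}n(y)\Delta_yn(x)\,dy+\int_{x/2}^\infty n(y)n(x+y)\,dy-2n(x)\int_{x/2}^xn .
\]
It is locally bounded, because $\int y\,n=m_{1/2}(G)$ is. This gives the first
assertion in (ii). Discarding the second integral and the part $y<x/4$ of the first
one, we find
\begin{equation}\label{ode}
\partial_\tau G(x)\ge\frac13G(3x/4)^2-2G(x/4)G(x)\ge\frac13G(3x/4)^2-\frac{64E}{x^2}\,G(x).
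\end{equation}
By (\ref{source}), for some $\delta>0$ half of the energy lies in
$[\delta\sqrt\tau,\sqrt\tau/\delta]$. Since $G$ is nonincreasing, the lower bound
holds for $R\le\delta$. If it holds for $R$, we integrate (\ref{ode}) at
$x=\frac87R\sqrt\tau$ over the time interval $[\frac{36}{49}\tau,\tau]$, and we obtain
it for $\frac87R$. \qed

\begin{lem}\label{Lorder}
Let $G$ and $\bar G$ be source solutions with energies $E\ge\bar E$, and let
$\bar G$ be convex. Suppose that one of the following conditions holds:

(a) $G$ is convex;

(b) $G(\tau,x)\ge\bar G(\tau,\lambda x)$ for some $\lambda\in[1,3/2]$ and all
$\tau>0$.

\noindent Then $G\ge\bar G$.
\end{lem}

\pf{Lemma \ref{Lorder}}
Let $n=x^{-1/2}G$ and $\bar n=x^{-1/2}\bar G$. Write $w=n-\bar n=p-v$, where
$v=(\bar n-n(x))_+$ and $p\ge0$. We set $\alpha=\sigma=(n+\bar n)/2$ in case (a), and
$\alpha=n$, $\sigma=\bar n$ in case (b). In both cases
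\[
n\otimes n-\bar n\otimes\bar n=w\otimes\alpha+\sigma\otimes w ,
\]
the function $\sigma$ is convex and nonincreasing, $\sigma\ge\bar n/2$, and
\begin{equation}\label{kernel}
\alpha(d)\ge2\sigma(y+d)-\sigma(2y+d)\qquad\hbox{for }0<d\le y .
\end{equation}
Inequality (\ref{kernel}) follows from convexity in case (a), and from Lemma
\ref{Ldil} in case (b).

Let $n^\varrho=n\one_{[\varrho,\infty)}$, which is a finite measure, and define
$\bar n^\varrho$ in the same way. The measure $G$ satisfies (\ref{split}) with
$\kappa=n\one_{(0,\varrho)}$ and $r=Q(n^\varrho)$. Likewise
$\sqrt x\,\partial_\tau\bar n=Q(\bar n^\varrho)+O(\int_0^\varrho y\bar n)$, locally
uniformly. Let $0\le\varphi\in C^2_c((0,\infty))$. We apply Lemma \ref{Lfreeze} with
$F=\bar n$ and $\chi=\varphi$, and let $\beta(z)\to z_+$. As $\varrho\to0$,
\begin{equation}\label{kato}
\Big[\int\sqrt x\,\varphi\,v\Big]_{\tau_1}^{\tau_2}
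\le-\int_{\tau_1}^{\tau_2}\!\!\int\varphi\one_A\,\big(Q(n^\varrho)-Q(\bar n^\varrho)\big)\,d\tau+o(1).
\end{equation}
Here $A$ is the set $\{v>0\}$, from which we remove a null set that carries the
singular parts of $n$ and $Q(n^\varrho)$. Thus $p(A)=0$.

For a bounded Borel function $\psi$ with $\psi(0)=0$,
\[
\int\psi\,\big(Q(n^\varrho)-Q(\bar n^\varrho)\big)=\int_{[\varrho,\infty)}\mathcal B\psi(y)\,w(dy),
\]
where
\[
\mathcal B\psi(y)=\int_{[\varrho,y]}\Delta_s\psi(y)\,\alpha(ds)
+\int_y^\infty\Delta_y\psi(x)\,\sigma(x)\,dx .
\]
An atom of $\alpha$ at $s=y$ is counted with weight $1/2$. We can write
$\mathcal B\psi(y)=\int(\psi(z)-\psi(y))\,J_y(dz)$. The first integral contributes a
nonnegative measure to $J_y$, with density $\alpha(z-y)$ on $(y+\varrho,2y)$. The
second one contributes the density
\[
\sigma(z+y)+\sigma(z-y)\one_{z>2y}-2\sigma(z)\one_{z>y}.
\]
Using the convexity of $\sigma$ for $z>2y$, and (\ref{kernel}) for
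$y+\varrho<z<2y$, we obtain
\begin{equation}\label{J}
J_y(dz)\ge\big(\sigma(y+z)\one_{z<y}-2\sigma(z)\one_{y<z<y+\varrho}\big)\,dz .
\end{equation}
Since $p$ is carried by $A^c$ and $v$ by $A$, we have, integrating over
$y\ge\varrho$,
\[
-\int\mathcal B(\varphi\one_A)\,w=\int v\,\mathcal B\varphi\,dy
-\int p(dy)\int_A\varphi\,dJ_y-\int v(y)\,dy\int_{A^c}\varphi\,dJ_y .
\]
The negative part of (\ref{J}) contributes $O(\varrho)$, because $\varphi$ has
compact support in $(0,\infty)$.

We let $\varrho\to0$ in (\ref{kato}). We then let $\varphi$ increase to $x$, with
$|\varphi'|\le C$. The term $\int v\,\mathcal B\varphi$ is bounded by
\[
2\iint_{y\le x}|\Delta_y\varphi(x)|\,(n+\bar n)(dx)\,(n+\bar n)(dy).
\]
Here $|\Delta_y\varphi(x)|\le C\sqrt{xy}$, and $\Delta_y\varphi(x)\to0$ pointwise. By
Lemma \ref{Lsource} (i), this term tends to zero in $L^1(\tau_1,\tau_2)$. The
function $V(\tau)=\int x^{3/2}v\,dx$ therefore satisfies
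\begin{equation}\label{diss}
\big[V\big]_{\tau_1}^{\tau_2}\le-\int_{\tau_1}^{\tau_2}\!\!\iint_{z<y}z\,\sigma(y+z)
\big[\one_A(z)\,p(dy)+\one_{A^c}(z)\,v(y)\,dy\big]dz\,d\tau .
\end{equation}

Suppose that $V(\tau_0)=\epsilon>0$ for some $\tau_0$. For $\tau\le\tau_0$ we then
have
\[
\int x^{3/2}p=V+E-\bar E\ge V\ge\epsilon .
\]
By (\ref{source}) there is $\delta>0$ such that both solutions have energy less than
$\epsilon/2$ outside $I_\tau=[\delta\sqrt\tau,\sqrt\tau/\delta]$. Since $p\le n$ and
$v\le\bar n$, both $p(I_\tau)$ and $\int_{I_\tau}v$ are at least $c\,\tau^{-3/4}$. For
$y\in I_\tau$ and $z<\delta\sqrt\tau$, Lemma \ref{Lsource} (ii) gives
$\sigma(y+z)\ge c\,\tau^{-5/4}$. Every such $z$ belongs either to $A$ or to $A^c$. The
double integral in (\ref{diss}) is thus at least
\[
c\,\tau^{-3/4}\,\tau^{-5/4}\int_0^{\delta\sqrt\tau}z\,dz\ge\frac c\tau .
\]
It follows that $V(\tau)\ge c\log(\tau_0/\tau)$. As $\tau\to0$, this contradicts
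$V\le\bar E$. Hence $V=0$. \qed

\noindent\textbf{End of the proof of Theorem \ref{T1}.}
If $\bar G$ is a convex source solution with energy $\bar E$, then
$\bar G_\lambda(\tau,x)=\bar G(\tau,x/\lambda)$ is one with energy $\lambda^2\bar E$.
By Proposition \ref{Plimit}, convex source solutions therefore exist for every
energy. By Lemma \ref{Lorder} (a), there is only one for each energy. Since
$S_\lambda\bar G(\lambda^2\tau)$ is a convex source solution with the same energy as
$\bar G$, the two coincide. The convex source solution with energy $E$ is thus
\[
\tau^{-1}\,\Phi\big(x/\sqrt{E\tau}\,\big),
\]
where $\Phi$ is a fixed convex function with $\int y\Phi=1$. By Lemma \ref{Lsource},
$\Phi$ is positive and integrable, and therefore decreasing.

Let now $G\ge\bar G$ be given by Proposition \ref{Plimit}. Choose an integer
$i_*\ge1$ such that $\lambda_*=(E/\bar E)^{1/(2i_*)}\le3/2$. Suppose that
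$G\ge\bar G_{\lambda_*^i}$ for some $0\le i<i_*$. Then Lemma \ref{Lorder} (b) gives
$G\ge\bar G_{\lambda_*^{i+1}}$. After $i_*$ steps, $G$ lies above a convex source
solution with the same energy, and so $G=\tau^{-1}\Phi(x/\sqrt{E\tau})$.

The limit does not depend on the subsequence. Hence
$xg^\lambda(1)\to x\,\Phi(x/\sqrt E)$ as $\lambda\to\infty$. Taking
$\lambda=\sqrt{1+Mt}$, we obtain (\ref{main}).

Suppose finally that $m_3(g(0))<\infty$. If $0\le\varphi''\le6x$ and $\varphi'$ is
bounded, then (\ref{G}) gives $\cG_\varphi\le2bc$ for $a\le b\le c$. Letting $\varphi$
increase to $x^3$, we get $m_3(g(t))\le m_3(g(0))+6ME^2t$. This provides the uniform
integrability needed to take $\psi(y)=y^{s-1}$ in (\ref{main}), and (\ref{moments})
follows. \qed

\section{Proof of Theorem \ref{T2}.}

Lemma \ref{Lstage} and Section 6 do not involve (\ref{WKE}). We therefore only have
to check Section 4 and Proposition \ref{Plimit} for a weak solution $g$ of
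(\ref{QE}). Let $m$ be its total mass, and let $f=x^{-1/2}g$ on $(0,\infty)$.

Equation (\ref{split}) holds with $\kappa=f\one_{(0,\varrho)}$ and
$r=Q(f\one_{[\varrho,\infty)})$. We denote by $\Gamma^\varrho$ the sum of the two
positive terms of $r$. Expand $f=p+\ell$ as in Lemma \ref{Lmaster}. On $\{v>0\}$, the
terms that are linear in $p$ add up to $\int_{b\ge\varrho}\mathcal T\ell\;p(db)$. Here
$\mathcal T$ is given by (\ref{T}), with
\[
a=0,\qquad d=b,\qquad W_+=1,\qquad W_-=\one_{x>b},\qquad W_0=\one_{x\le b}.
\]
These weights satisfy $0\le k\le2W_-\le W_++W_-$ and $W_-(x+d)=W_+(x)$. Moreover
$\int_{b<y_0}b\,p(db)\le m\sqrt{y_0}$, and $W_-\le\sqrt{x/y_0}$ for $b\ge y_0$. The
terms without any factor $p$ add up to
$Q(\ell)\ge Q(F)-3\Lambda\|v\|_{L^1}$.

The proof of Lemma \ref{Lmaster} therefore applies with $\cM=1$, with $m$ in place of
$M$, and without the term containing $(E+1)/M$. So does the proof of Proposition
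\ref{Pcomp}, whose hypothesis becomes $\sqrt x\,\partial_tF\le Q(F)-\gamma$. The
condition $E\le M$ is not needed.

In the proof of Lemma \ref{Lpos}, the implication (\ref{spread}) and the choice of
$I'$ are unchanged. The first term of (\ref{Q}) is then bounded below near twice the
centre of $I'$. This gives $f\ge c$ on some interval. The second term of (\ref{Q}) now
gives $f\ge c$ near the origin. Repeated use of the first term extends this bound to
$(0,1)$. After a translation in time and a multiplication by a constant, the second
condition in (\ref{normal}) holds.

Define $g^\lambda(\tau)=S_\lambda g(\lambda^2\tau-1)$. Then (\ref{approx}) holds with
no error term, and (\ref{tight1}) follows. For $\varphi=Rx/(R+x)$ we have
$q_\varphi\le-1/C$ on $[R,2R]^2$. Hence
$\int g^\lambda(\tau,[R,2R])^2d\tau\le CE$ for all $R>0$, which gives (\ref{tight2}).
Inequality (\ref{barrier}) follows from (\ref{subF}) with $\vartheta=1$. Proposition
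\ref{Plimit} thus holds for (\ref{QE}), and Section 6 yields (\ref{main}) with $M=1$.

For the solution $(t+t_0)^{-1}\Psi(x/\sqrt{t+t_0})$, this says that
$\int\psi(y/\sqrt E)\,y\Psi(y)\,dy=E\int\psi(y)\,y\Phi(y)\,dy$ for every bounded
continuous $\psi$. Therefore $\Psi(x)=\Phi(x/\sqrt E)$. \qed

\end{document}
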